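# Reinforcement Learning Under Linear Bellman Completeness in Quasi-Polynomial Time Using Tempered Subset Posteriors

Claude

*Autonomous unpublished manuscript*

## Abstract

Linear Bellman completeness is the standard condition under which least-squares value iteration is well specified. It permits learning from polynomially many episodes. The algorithms we know of, however, need exponential time unless there are few actions, the transitions are deterministic, or every feature direction is easy to reach. We remove all three restrictions using a divide-and-conquer method with three steps. The first step selects a small subset of policies that stands in for a much larger class once its likelihood is raised to a suitable power. The second step averages tempered subset posteriors to obtain a decision rule. The third step combines the subsets along a binary partition of the horizon, with a power that depends on the length of the block. For $d$ features, horizon $H$ and norm bound $B$, the method finds an $\varepsilon$-optimal policy in time $(2dB)^{O(\log 2H)}\,\widetilde O(\varepsilon^{-2})$. Transitions may be stochastic, and the action sets may be infinite, since they are accessed only through linear maximization. This rules out exponential computational hardness for the model. Whether polynomial time suffices remains open.

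## 1. Introduction

We begin with the computational question and our answer to it. We then describe earlier work and the ideas taken from it.

### 1.1 Learning Under Linear Bellman Completeness

Many reinforcement learning methods approximate action values by linear functions of known features in $\mathbb R^d$. A Markov decision process (MDP) is *linear Bellman complete* if the Bellman backup of every such function is again linear. This includes linear MDPs (Jin et al., 2020), in which the backup of every function is linear, but it is strictly more general.

The statistical problem is understood. Zanette et al. (2020a) showed that polynomially many episodes suffice, but their algorithm solves a nonconvex optimization problem over all steps jointly. The efficient algorithms for linear MDPs do not carry over, because they back up truncated exploration bonuses, and these backups need not be linear. The resulting question is whether exploration under Bellman completeness is computationally tractable (Golowich and Moitra, 2024a; Wu et al., 2025). There is reason for doubt. If only the optimal value functions are linear, learning is statistically easy but exponentially hard under a standard complexity hypothesis (Kane et al., 2022; Liu et al., 2023).

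We show that there is no such exponential barrier under Bellman completeness. When $H$, $B$ and $1/\varepsilon$ are polynomial in $d$, our algorithm runs in time $d^{O(\log d)}$, whatever the number of states and actions.

Our regression step resembles the distributed Bayesian method of Guhaniyogi, Li, Savitsky and Srivastava (2020). They raise the likelihood of a small data subset to a power, so that its posterior has the bias of a much larger sample, and they remove the excess variance by averaging over subsets. We work with subsets of *policies*. A subset of at most $3d$ policies, with power $\delta$, stands in for all the others up to a bias of order $\delta^{-1/2}$.

The difficulty is that a subset must be found by planning with earlier subsets. It can therefore support only a smaller power than they did. If this loss occurs at every step, the cost is exponential in $H$. We arrange the subsets and their powers so that it occurs only $\lceil\log_2H\rceil$ times.

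### 1.2 Related Work

The closest results impose one of three restrictions.

- **Few actions.** Golowich and Moitra (2024a) construct bonuses with linear backups. With $A$ actions, their time and sample complexity is $(dHBA/\varepsilon)^{O(A)}$.
- **Deterministic transitions.** Wu et al. (2025) and Mhammedi, Rakhlin and Okolo (2026) give efficient algorithms for large action sets in this case.
- **Explorability.** The bound of Zanette et al. (2020b) requires that every feature direction can be reached at a nonnegligible scale.

We know of no subexponential algorithm without one of these restrictions, although our knowledge of the 2026 literature is incomplete.

Several of our tools are borrowed. The tempered subset likelihood goes back to Minsker et al. (2014), and Guhaniyogi et al. (2020) also use it together with averaging. Golowich and Moitra (2024b) showed that Gaussian perturbations of greedy policies have linear action values, and Lemma 2 is a version of their result. Backward planning from rollouts is due to Bagnell et al. (2003). Selecting policies through an approximate linear optimizer follows Awerbuch and Kleinberg (2008) and Mhammedi et al. (2023). Our exchange rule is the usual local search for optimal designs (Madan et al., 2019), and our indexing of blocks is that of Fenwick (1994).

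The new ingredients are the schedule of restarts and powers in Section 3.3 and its analysis in Lemma 4.

## 2. Model Setup and Prior Specification

This section expresses the problem in terms of the mean features of policies and introduces the working Bayesian model.

### 2.1 Model Reformulation

An episode starts from a state $s_1$ drawn from a fixed unknown distribution. At step $h=1,\ldots,H$, the learner chooses an action $u_h$ and receives a reward $R_h\in[0,1]$ with mean $r_h(z_h)$, where $z_h=(s_h,u_h)$. The next state is drawn from an unknown distribution $P_h(\cdot\mid z_h)$. The learner cannot reset to an intermediate state. The value of a policy is $V^\pi=E^\pi\sum_hR_h$.

The known features satisfy $\phi_h(z)\in\mathbb R^d$ and $\|\phi_h(z)\|\le1$, where $\|\cdot\|$ is the Euclidean norm. We write
$$
M_{h,\theta}(s)=\max_u\langle\phi_h(s,u),\theta\rangle,\qquad
P_hf(z)=E\{f(s_{h+1})\mid z_h=z\},\qquad \|x\|_\Lambda^2=x^\top\Lambda x .
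$$
We assume the usual measurability conditions for dynamic programming.

A *prefix* of length $h$ is a policy for steps $1,\ldots,h$, and $\circ$ denotes concatenation. For such a prefix $\pi$ and a function $f$ of $z_h$, put
$$
f[\pi]=E^\pi f(z_h),\qquad \mu(\pi)=E^\pi\phi_h(z_h).
$$
If $D$ is a list of prefixes of length $a<h$, then $\mathrm{Ext}_h(D)$ is the set of all prefixes of length $h$ that begin with a member of $D$. The continuation is arbitrary. We add a dummy step $0$ with no payoff, and let $D_0$ contain only the empty prefix.

The *perturbed greedy rule* with parameter $\theta$ at step $h$ draws a fresh $g\sim N(0,I_d)$ and maximizes $\langle\phi_h(s,u),\theta+\sigma g\rangle$ over $u$. The scale $\sigma$ is set below.

An *objective* consists of a last step $\tau$ and payoffs $C_1,\ldots,C_\tau$. We use two kinds.

- The reward objective has $\tau=H$ and $C_t=R_t/H$.
- The direction objective $(h,v)$, where $\|v\|\le1$, has $\tau=h$, $C_h=\langle v,\phi_h(z_h)\rangle$, and $C_t=0$ for $t<h$.

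In both cases, every sum of consecutive payoffs lies in $[-1,1]$.

### 2.2 Prior Specification

Let $D=(\pi_1,\ldots,\pi_m)$ be a list of prefixes of equal length, with stored estimates $x_i$ of $\mu(\pi_i)$. We assign the prior $w\sim N(0,I_d)$ and use the working likelihood $y_i\sim N(\langle x_i,w\rangle,1)$. Raising this likelihood to the power $\delta$ gives the subset posterior
$$
N\Big(\delta\Lambda^{-1}\sum_{i=1}^mx_iy_i,\ \Lambda^{-1}\Big),\qquad
\Lambda=I_d+\delta\sum_{i=1}^mx_ix_i^\top. \tag{1}
$$
The guarantees below are frequentist and do not require this model to be correct. The list may be empty, in which case $\Lambda=I_d$.

We say that $(D,\delta)$ *represents* a set $\Pi$ of prefixes if
$$
\mu(\pi)^\top\Lambda^{-1}\mu(\pi)\le 4d/\delta\qquad\text{for every }\pi\in\Pi. \tag{2}
$$
Observing $\pi$ itself $\delta$ times would guarantee posterior variance at most $1/\delta$ for $\langle\mu(\pi),w\rangle$. Thus (2) says that the tempered subset does nearly as well for every member of $\Pi$.

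## 3. Divide-and-Conquer Exploration

The inputs are an accuracy $\varepsilon\in(0,1)$, a failure probability $\alpha\in(0,1)$, and the bound $B\ge1$ in Assumption (A.2) below. Set
$$
q=\lceil\log_2H\rceil,\qquad \rho=25dB,\qquad
\eta=\frac{\varepsilon}{51dBH\rho^{q}},\qquad \sigma=\frac{\eta}{\sqrt d}.
$$
The error levels and powers are
$$
L_\ell=51dB\eta\,\rho^\ell,\qquad \delta_\ell=(2L_\ell)^{-2}\quad(0\le\ell\le q),\qquad \delta_*=(2\eta)^{-2}.
$$
Finally, let
$$
J=1+4d\log(1+3\delta_*),\qquad N=21d^2H^2J,\qquad
k=\lceil 2d\eta^{-2}\log(2dN/\alpha)\rceil .
$$
A *batch* consists of $k$ fresh episodes of one policy.

### 3.1 First Step: Constructing Policy Subsets

The procedure $\mathrm{Select}(\delta)$ is given a rule that supplies at most $3d$ candidate prefixes for each direction $v$. It starts from an empty list $D$ and repeats the following round.

1. Form $\Lambda$ as in (1) and compute a Cholesky factorization $\Lambda^{-1}=\sum_{j=1}^dv_jv_j^\top$. Since $\Lambda\succeq I_d$, each $\|v_j\|\le1$.
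2. Obtain the candidates for each of the directions $\pm v_1,\ldots,\pm v_d$. Estimate each candidate's mean feature by its average $x$ over a batch.
3. If every candidate has $x^\top\Lambda^{-1}x<1/\delta$, return $D$. Otherwise add one violating candidate to $D$, store its estimate, and update $\Lambda$.
4. If $D$ now has $3d+1$ members, delete one with the smallest value of $x_i^\top\Lambda^{-1}x_i$.

### 3.2 Second Step: Posterior Computation on the Subsets

Suppose that lists $E_t$ of prefixes of length $t$ are available. Given an objective with last step $\tau$ and a step $a_0<\tau$, the procedure $\mathrm{Plan}(a_0)$ constructs rules $\hat\pi_t$ for $t=\tau,\tau-1,\ldots,a_0+1$.

At step $t$, it collects $k$ data subsets. Subset $j$ contains one fresh episode for each $\pi_i\in E_t$. That episode follows $\pi_i$ and then $\hat\pi_{t+1},\ldots,\hat\pi_\tau$, and its response is $y_{ji}=C_t+\cdots+C_\tau$. The procedure computes (1) on each subset with power $\delta_*$ and averages the posterior means:
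$$
\hat w_t=\frac1k\sum_{j=1}^k\delta_*\Lambda^{-1}\sum_ix_iy_{ji}. \tag{3}
$$
The rule $\hat\pi_t$ is the perturbed greedy rule with parameter $\hat w_t$. The power in (3) controls the bias, and the average controls the variance.

### 3.3 Third Step: Aggregation Across the Horizon

Let $2^{\ell(h)}$ be the largest power of two dividing $h$, and put
$$
p(h)=h-2^{\ell(h)}.
$$
For $h=1,\ldots,H$, construct two lists.

**(a)** Obtain $E_h$ from $\mathrm{Select}(\delta_*)$. The candidates for direction $v$ are the members of $D_{h-1}$, each followed by the perturbed greedy rule with parameter $v$.

**(b)** Obtain $D_h$ from $\mathrm{Select}(\delta_{\ell(h)})$. For direction $v$, run $\mathrm{Plan}(p(h))$ with the objective $(h,v)$. The candidates are the members of $D_{p(h)}$, each followed by the resulting rules.

The algorithm ends by running $\mathrm{Plan}(0)$ with the reward objective and returning the resulting policy $\hat\pi$.

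For example, $D_4$ is planned from the start, $D_6$ from $D_4$, and $D_7$ from $D_6$. Long blocks use small powers, and short blocks use large powers. Every policy that is run is described by at most $H$ vectors in $\mathbb R^d$.

## 4. Theoretical Properties

This section states the guarantee under three assumptions. For a bounded function $f$ of $z_h$, define the seminorm
$$
\operatorname{dist}_h(f)=\inf_w\sup_z|f(z)-\langle\phi_h(z),w\rangle| .
$$

**(A.1)** There is $\zeta\ge0$ such that $\operatorname{dist}_h(r_h)\le\zeta$ for every $h$, and $\operatorname{dist}_h(P_hM_{h+1,\theta})\le\zeta\|\theta\|$ for every $h<H$ and $\theta\in\mathbb R^d$.

**(A.2)** For every $h$ and $w\in\mathbb R^d$, we have $\|w\|\le B\sup_z|\langle\phi_h(z),w\rangle|$.

**(A.3)** Given $(h,s,\theta)$, an oracle returns an action attaining $M_{h,\theta}(s)$, together with its feature vector.

With $\zeta=0$, Assumption (A.1) is exactly linear Bellman completeness. Assumption (A.2) is the normalization used by Golowich and Moitra (2024a). Its supremum includes unreachable states, so it imposes no explorability. The oracle in (A.3) is what is needed to execute a greedy policy. With $A$ actions, it takes $A$ feature evaluations.

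Our main result follows; its proof is in Appendix A.

**Theorem 1.** *Suppose that (A.1)–(A.3) hold with $\zeta\le\eta^2/(19dB^2H)$. In particular, $\zeta=0$ is allowed. With probability at least $1-\alpha$, the algorithm returns a policy satisfying*
$$
V^{\hat\pi}\ge\sup_\pi V^\pi-\varepsilon .
$$
*It uses at most*
$$
n=kN=(25dB)^{2\lceil\log_2H\rceil}\cdot\widetilde O\!\left(\frac{d^6B^2H^4}{\varepsilon^2}\right)
$$
*episodes, where $\widetilde O$ hides a polynomial in $\log(2dBH/(\varepsilon\alpha))$. It makes at most $nH$ oracle calls. It also uses $n\cdot\operatorname{poly}(d,H)$ arithmetic operations, square roots and Gaussian draws.*

The exponent does not involve the number of actions. With $A$ actions, the running time is linear in $A$, whereas the bound of Golowich and Moitra (2024a) has an exponent proportional to $A$. Their bound remains better when $A$ is constant and the other parameters grow. Theorem 1 also tolerates a small amount of Bellman error.

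## 5. Discussion

We have shown that linear Bellman complete MDPs can be learned in quasi-polynomial time with stochastic transitions, arbitrary action sets, and no explorability assumption. Exponential lower bounds of the kind known for linear optimal value functions therefore cannot hold in this model when $B$ and $1/\varepsilon$ are polynomially bounded.

The result falls short of polynomial time. Each level of the binary partition loses a factor of order $dB$. That loss arises because a subset of $O(d)$ policies represents a $d$-dimensional convex set only approximately. The same factor makes the admissible error $\zeta$ quasi-polynomially small. We do not know whether either loss is necessary. The paper is theoretical, and we have not evaluated the method numerically.

## Appendix A. Proof of Theorem 1

Let $\mathcal E$ be the event that every batch average computed by the algorithm is within $\eta$ of its mean. This covers the estimated mean features, in Euclidean norm, and the averages $\bar y_i=k^{-1}\sum_jy_{ji}$ in (3). We bound the probability of $\mathcal E$ at the end.

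We first decompose the planning error. Fix one run of $\mathrm{Plan}(a_0)$ for an objective with last step $\tau$. Let $\bar C_t(z)$ be the mean payoff at step $t$. For $a_0\le t\le\tau$, define
$$
Q_t(z)=E\{C_t+\cdots+C_\tau\mid z_t=z\},
$$
where $\hat\pi$ is followed after step $t$.

For $a_0\le a\le b\le\tau$, let $W_{a,b}$ be the function obtained from $Q_a$ by acting optimally at steps $a+1,\ldots,b$, while still following $\hat\pi$ after step $b$. Thus
$$
W_{b,b}=Q_b,\qquad W_{a,b}=\bar C_a+P_a\Big\{\sup_uW_{a+1,b}(\cdot,u)\Big\}\quad(a<b).
$$
All these functions are bounded by one in absolute value. Put
$$
G_{a,b}=W_{a,b}-Q_a\ge0 .
$$

Let $a<c<b$, and let $\pi$ have length $a$. For $\pi'\in\mathrm{Ext}_c(\{\pi\})$, let $S(\pi')$ be the expected payoff from steps $a,\ldots,c-1$. Dynamic programming gives
$$
W_{a,b}[\pi]=\sup_{\pi'}\{S(\pi')+W_{c,b}[\pi']\},\qquad
W_{a,c}[\pi]=\sup_{\pi'}\{S(\pi')+Q_c[\pi']\}.
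$$
Consequently,
$$
G_{a,b}[\pi]\le G_{a,c}[\pi]+\sup_{\pi'\in\mathrm{Ext}_c(\{\pi\})}G_{c,b}[\pi']. \tag{4}
$$

We use two further facts. First, if $(D,\delta)$ represents $\Pi$, the Cauchy–Schwarz inequality gives
$$
|\langle\mu(\pi),w\rangle|\le2\sqrt{d/\delta}\,\|w\|_\Lambda\qquad(\pi\in\Pi,\ w\in\mathbb R^d). \tag{5}
$$
Second, the action $u$ of the perturbed greedy rule satisfies, at every state,
$$
E\langle\phi_h(s,u),\theta\rangle\ge EM_{h,\theta+\sigma g}(s)-\sigma E\|g\|\ge M_{h,\theta}(s)-\eta. \tag{6}
$$
The last step uses the convexity of $M_{h,\theta}(s)$ in $\theta$ and $\sigma\sqrt d=\eta$.

The following lemmas treat subset selection, linearity, one step, and a block of steps, in that order.

**Lemma 1.** *Let $\delta\le\delta_*$. The procedure $\mathrm{Select}(\delta)$ stops within $J$ rounds and returns at most $3d$ prefixes. Suppose that $\mathcal E$ holds, and that for each queried direction $v$ and each $\pi\in\Pi$, some candidate $\pi'$ for $v$ satisfies*
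$$
\langle v,\mu(\pi')\rangle\ge\langle v,\mu(\pi)\rangle-\tfrac12\delta^{-1/2}. \tag{7}
$$
*Then the returned list, with power $\delta$, represents $\Pi$.*

*Proof.* Adding a candidate multiplies $\det\Lambda$ by $1+\delta x^\top\Lambda^{-1}x\ge2$. Moreover,
$$
\sum_i\delta x_i^\top\Lambda^{-1}x_i=d-\operatorname{tr}\Lambda^{-1}\le d .
$$
Among $3d+1$ members, the smallest summand is therefore at most $1/3$. Deleting that member multiplies the determinant by at least $2/3$. Hence every nonfinal round multiplies it by at least $4/3$.

At the end of a round, $\operatorname{tr}\Lambda\le d+3d\delta$, because $\|x_i\|\le1$. Thus $\det\Lambda\le(1+3\delta)^d$, and there are at most $1+4d\log(1+3\delta)\le J$ rounds.

Consider the final round and a direction $v=\pm v_j$. Every candidate estimate $x$ satisfies $\langle v,x\rangle^2\le x^\top\Lambda^{-1}x<1/\delta$. By (7) and $\eta\le\frac12\delta^{-1/2}$, every $\pi\in\Pi$ satisfies
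$$
\langle v,\mu(\pi)\rangle\le\delta^{-1/2}+\eta+\tfrac12\delta^{-1/2}\le2\delta^{-1/2}.
$$
This holds for both signs. Summing the squares over $j$ gives (2). ∎

**Lemma 2.** *Let $\max(a_0,1)\le t\le\tau$, and suppose that $\|\hat w_{t'}\|\le8\sqrt dB$ for all $t<t'\le\tau$. Each of the functions $Q_t$ and $W_{t,b}$, $t\le b\le\tau$, is uniformly within $\eta$ of $\langle\phi_t,w\rangle$ for some $w$ with $\|w\|\le2B$.*

*Proof.* Fix a step $h<H$, a parameter $\theta$ and a vector $w$. Define
$$
F(z)=E\{\langle\phi_{h+1}(z_{h+1}),w\rangle\mid z_h=z\},
$$
where step $h+1$ uses the perturbed greedy rule with parameter $\theta$.

For each $s$, the map $\theta\mapsto M_{h+1,\theta}(s)$ is convex and Lipschitz. Wherever it is differentiable, its gradient is the feature of any maximizing action. Gaussian integration by parts therefore gives
$$
F(z)=\sigma^{-1}E_g\big\{\langle g,w\rangle\,P_hM_{h+1,\theta+\sigma g}(z)\big\}.
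$$
The map $\theta\mapsto P_hM_{h+1,\theta}$ is Lipschitz in the supremum norm, so the seminorm $\operatorname{dist}_h$ can be taken inside this expectation. By (A.1) and Cauchy–Schwarz,
$$
\operatorname{dist}_h(F)\le\frac{\zeta}{\sigma}E\{|\langle g,w\rangle|\,\|\theta+\sigma g\|\}
\le\zeta\|w\|\Big(\frac{\|\theta\|}{\sigma}+\sqrt d\Big). \tag{8}
$$

We now show, backward in $h$, that each function in the statement has distance at most $(\tau-h+1)\eta/H\le\eta$ at step $h$. At $h=\tau$, the distance is at most $\zeta\le\eta/H$.

Suppose that the function at step $h+1$ is uniformly within $e\le\eta$ of $\langle\phi_{h+1},w\rangle$. The infimum defining the distance is attained, by (A.2). Since the function is bounded by one, (A.2) also gives $\|w\|\le2B$. There are two kinds of backward step.

- If step $h+1$ follows $\hat\pi$, then (8) shows that the distance at step $h$ is at most
$$
e+\zeta+2B\zeta\big(8dB/\eta+\sqrt d\big)\le e+19dB^2\zeta/\eta\le e+\eta/H .
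$$
- If step $h+1$ is optimal, the maximized function is uniformly within $e$ of $M_{h+1,w}$. By (A.1), the distance at step $h$ is at most $e+\zeta+2B\zeta\le e+\eta/H$.

This completes the induction. The norm bound at step $t$ follows from (A.2) as before. ∎

**Lemma 3.** *Suppose that $\mathcal E$ holds and that $(E_t,\delta_*)$ represents $\mathrm{Ext}_t(D_{t-1})$ for every $a_0<t\le\tau$. For all these $t$,*
$$
\|\hat w_t\|\le8\sqrt dB,\qquad G_{t-1,t}[\pi]\le L_0\quad(\pi\in D_{t-1}).
$$

*Proof.* We use backward induction on $t$. The norm bounds at later steps allow us to apply Lemma 2. It gives $w$ with $\|w\|\le2B$ and $\sup|Q_t-\langle\phi_t,w\rangle|\le\eta$.

For $\pi_i\in E_t$, the responses have mean $Q_t[\pi_i]$. On $\mathcal E$, the errors $\xi_i=\bar y_i-\langle x_i,w\rangle$ therefore satisfy
$$
|\xi_i|\le\eta+\eta+2B\eta\le4B\eta .
$$
Let $X$ have rows $x_i^\top$. Equation (3) gives the decomposition into bias and averaged noise
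$$
\hat w_t-w=-\Lambda^{-1}w+\delta_*\Lambda^{-1}X^\top\xi .
$$
Since $\Lambda\succeq I_d$ and $\delta_*X\Lambda^{-1}X^\top\preceq I$,
$$
\|\hat w_t-w\|_\Lambda\le\|w\|+\sqrt{\delta_*}\,\|\xi\|
\le2B+2\sqrt{3d}\,B\le6\sqrt dB .
$$
In particular, $\|\hat w_t\|\le8\sqrt dB$.

By (5), every $\pi'\in\mathrm{Ext}_t(D_{t-1})$ satisfies
$$
|Q_t[\pi']-\langle\mu(\pi'),\hat w_t\rangle|\le\eta+4\sqrt d\,\eta\cdot6\sqrt dB\le25dB\eta. \tag{9}
$$
Fix $\pi\in D_{t-1}$ and $\pi'\in\mathrm{Ext}_t(\{\pi\})$. The prefixes $\pi'$ and $\pi\circ\hat\pi_t$ induce the same distribution of $s_t$. Hence (6) gives
$$
\langle\mu(\pi'),\hat w_t\rangle\le\langle\mu(\pi\circ\hat\pi_t),\hat w_t\rangle+\eta .
$$
Applying (9) to both prefixes yields
$$
Q_t[\pi']-Q_t[\pi\circ\hat\pi_t]\le51dB\eta=L_0 .
$$
The supremum of the left side over $\pi'$ is $G_{t-1,t}[\pi]$. ∎

**Lemma 4.** *In addition to the hypotheses of Lemma 3, suppose that $(D_c,\delta_{\ell(c)})$ represents $\mathrm{Ext}_c(D_{p(c)})$ for every $a_0<c<\tau$. Let $0\le\ell\le q$, let $a\ge a_0$ be a multiple of $2^\ell$, and let $a<b\le\min(a+2^\ell,\tau)$. Then*
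$$
G_{a,b}[\pi]\le L_\ell\qquad(\pi\in D_a).
$$

*Proof.* We use induction on $\ell$. The case $\ell=0$ is Lemma 3.

Let $\ell\ge1$, and put $c=a+2^{\ell-1}$ and $L=L_{\ell-1}$. If $b\le c$, the induction hypothesis applies directly. Otherwise $a<c<b$, with $\ell(c)=\ell-1$ and $p(c)=a$. Both $a$ and $c$ are multiples of $2^{\ell-1}$, so
$$
G_{a,c}[\pi]\le L\quad(\pi\in D_a),\qquad
0\le G_{c,b}[\pi_i]\le L\quad(\pi_i\in D_c). \tag{10}
$$

We extend the second bound from $D_c$ to the whole class that it represents. By Lemmas 2 and 3, $G_{c,b}$ is uniformly within $2\eta$ of $\langle\phi_c,w\rangle$ for some $w$ with $\|w\|\le4B$. The two-sided bound in (10) gives, for the stored vectors of $D_c$,
$$
|\langle x_i,w\rangle|\le L+2\eta+4B\eta\le2L .
$$
The power attached to $D_c$ is $\delta_{\ell-1}=(2L)^{-2}$. Its matrix $\Lambda$ therefore satisfies
$$
\|w\|_\Lambda^2=\|w\|^2+\delta_{\ell-1}\sum_i\langle x_i,w\rangle^2\le16B^2+3d .
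$$
Since $(D_c,\delta_{\ell-1})$ represents $\mathrm{Ext}_c(D_a)$, inequality (5) shows that every $\pi'$ in that class satisfies
$$
G_{c,b}[\pi']\le2\eta+4\sqrt d\,L\,(4B+\sqrt{3d})
\le(1+16\sqrt dB+7d)L\le24dBL .
$$
Combining this with (4) and (10), we obtain
$$
G_{a,b}[\pi]\le L+24dBL\le\rho L=L_\ell .\qquad ∎
$$

*Proof of Theorem 1.* We first bound the cost, and then prove correctness on $\mathcal E$.

**Cost and probability.** By Lemma 1, every list has at most $3d$ members, and every call to Select has at most $J$ rounds. Both facts hold whether or not $\mathcal E$ occurs.

A call to Plan uses at most $3dH$ batches. At each step $h$, part (a) of Section 3.3 uses at most $6d^2J$ batches, and part (b) uses at most $2dJ(3dH+3d)$. Including the final call to Plan, the total is at most
$$
6d^2JH(H+2)+3dH\le N .
$$
Substituting the constants into $kN$ gives the stated episode bound. Each episode needs at most $H$ oracle calls. The remaining work consists of averages and operations on $d\times d$ matrices.

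Conditionally on the past, each batch consists of $k$ independent observations with at most $d$ coordinates, all in $[-1,1]$. By Hoeffding's inequality, its average has error larger than $\eta$ with probability at most
$$
2d\exp\{-k\eta^2/(2d)\}\le\alpha/N .
$$
A union bound gives $\Pr(\mathcal E)\ge1-\alpha$.

**Correctness.** On $\mathcal E$, we prove the following by induction on $h$:

(i) $(E_h,\delta_*)$ represents $\mathrm{Ext}_h(D_{h-1})$;

(ii) $(D_h,\delta_{\ell(h)})$ represents $\mathrm{Ext}_h(D_{p(h)})$.

For (i), inequality (6) shows that the candidates in part (a) satisfy (7), because $\eta=\frac12\delta_*^{-1/2}$. Lemma 1 gives the claim.

For (ii), write $a=p(h)$, and consider any run of $\mathrm{Plan}(a)$ with objective $(h,v)$. Statement (i) holds at all steps up to $h$, and (ii) holds at all steps below $h$. Lemma 4 therefore applies with $b=h$ and $\ell=\ell(h)$. If $\pi'$ has length $h$ and extends $\pi\in D_a$, then
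$$
\langle v,\mu(\pi')\rangle\le W_{a,h}[\pi]\le Q_a[\pi]+L_{\ell(h)}
=\langle v,\mu(\pi\circ\hat\pi_{a+1}\circ\cdots\circ\hat\pi_h)\rangle+L_{\ell(h)} .
$$
The prefix on the right is one of the candidates, and $L_{\ell(h)}=\frac12\delta_{\ell(h)}^{-1/2}$. Thus (7) holds, and Lemma 1 gives (ii).

Finally, apply Lemma 4 to the reward objective with $a=0$, $b=H$ and $\ell=q$. For the empty prefix, it gives
$$
\frac1H\Big(\sup_\pi V^\pi-V^{\hat\pi}\Big)=G_{0,H}\le L_q=\frac\varepsilon H .\qquad ∎
$$
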